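\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\DeclareMathOperator{\Div}{div}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\CCC}{\mathcal C}
\newcommand{\EEE}{\mathcal E}
\newcommand{\VVV}{\mathcal V}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The CLT for the Liouville measure in non-positive curvature]
{A central limit theorem for the Liouville measure in non-positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the classical Central Limit Theorem for the Liouville measure on every
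closed real-analytic rank one manifold of non-positive curvature, in every
dimension. It applies to all mean zero H\"older observables which vanish near the
singular set. The variance is zero exactly when the observable has zero integral
around every closed geodesic. No pressure gap is needed, and nothing is assumed
about the structure of the singular set. The result also holds for smooth metrics
whose geodesics escape from the singular set at some polynomial rate, however
slow. The main step is an $L^2$ estimate on the distortion of the Liouville measure
along large spheres.
\end{abstract}

\maketitle

\section{Introduction}

The most direct way to choose a geodesic at random is to pick its initial point and
direction uniformly, that is, according to the Liouville measure $m$. In negative
curvature, the time averages along such a geodesic have Gaussian fluctuations, by a
theorem of Ratner \cite{Ra}. We ask whether this persists on a closed rank one
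manifold $M$ of non-positive curvature. Here the geodesic flow $(g_t)$ has a compact
invariant set $\Sing\subset T^1M$ on which hyperbolicity fails, and typical orbits
make arbitrarily long visits to its vicinity.

Thompson and Wang \cite{TW} drew attention to the lack of a Central Limit Theorem
(CLT) for equilibrium states in this setting. They proved an asymptotic substitute,
for sequences of measures built from closed geodesics. Their work rests on that of
Burns, Climenhaga, Fisher and Thompson \cite{BCFT}, which requires a gap between the
pressure of $\Sing$ and the full pressure. The Liouville measure is an equilibrium
state for the geometric potential, and for this potential a single flat geodesic
destroys the gap.

The closest earlier results are due to Lima, Matheus and Melbourne. They proved the
CLT for $m$ on certain surfaces whose curvature vanishes along one closed geodesic
\cite{LMM1}, and a CLT with normalization $\sqrt{T\log T}$ on certain surfaces with a
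flat cylinder \cite{LMM2}. Both papers use an explicit description of the flow near
$\Sing$, where the metric is that of a surface of revolution. In higher dimensions
$\Sing$ can have positive entropy and no such description is available. Even
ergodicity of $m$ is recent: see Liu and Liu \cite{LL} for real-analytic manifolds,
and Rodriguez Hertz, Rodriguez Hertz and Wu \cite{RRW} for surfaces.

For an observable $f$, we write $F(v,T)=\int_0^Tf(g_tv)\,dt$. The simplest form of
our result is the following.

\begin{thma}\label{A}
Let $M$ be a closed real-analytic rank one manifold of non-positive curvature. Let
$f\colon T^1M\to\RR$ be a H\"older continuous function which vanishes on a
neighborhood of $\Sing$ and has $\int f\,dm=0$. Then there is $\sigma\ge0$ such that,
with respect to $m$,
\[
\frac{F(\cdot,T)}{\sqrt T}\longrightarrow\mathcal N(0,\sigma^2)
\quad\text{in distribution as }T\to\infty .
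\]
Moreover, $\sigma=0$ if and only if $f$ has zero integral around every closed geodesic.
\end{thma}

Since $\Sing$ is a closed null set, these observables are dense among the mean zero
functions in $L^2(m)$. Analyticity is used only to show that orbits leave the
vicinity of $\Sing$ at \emph{some} polynomial rate. Theorem \ref{main} gives the same
conclusion for every smooth metric with this property. In that generality a
restriction on $f$ near $\Sing$ is necessary, because of \cite{LMM2}. We do not know
whether it can be removed for analytic metrics.

We describe the technique. We write $f$ as the divergence of a vector field, and
split the field into unstable and stable parts, as in Ruelle's work on linear
response \cite{Ru}. The correlations of each part can be summed by integration by
parts, provided that its divergence is slightly better than square integrable. This
divergence involves a vector $\omega$, which is the logarithmic gradient of the
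conditional density of $m$ along a large sphere. After a visit of length $L$ to the
vicinity of $\Sing$, the natural pointwise bound on $\omega$ is of order $L$. We know
little more than that $L$ has finite mean, so this falls short by a full power of $L$.

The heart of the paper is the recovery of that power on average. An integration by
parts reduces $\int|\omega|^2dm$ to a one-sided bound on the fourth derivatives of a
distance function. By the triangle inequality, these are controlled by a single
curvature term: the second derivative of the sectional curvature of a plane, in a
direction tangent to that plane. The second Bianchi identity shows that, along
nearly flat segments, this term can be large only on a set which behaves as though
it had codimension two.

Several ingredients have a history. Bounding derivatives of the curvature by means of
its sign is a theme of Gerber and Wilkinson \cite{GW}. The comparison of a
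non-negative function with the square of its Hessian comes from Fefferman and Phong
\cite{FP}, and the passage from smooth functions to semialgebraic ones from Yomdin
\cite{Y}. The integral $\int|\omega|^2dm$ is a Fisher information; see \cite{BBP} for
a different use of Fisher information identities in random dynamics. To pass from a
variance bound to the CLT, we use the symbolic dynamics of \cite{ALP,LP} and a
variant of an argument of Gou\"ezel \cite{Go}.

Section \ref{background} collects the background. In \S\ref{construction} we
construct the approximate unstable bundles and prove the estimate on $\omega$. The
main theorem is proved in \S\ref{s.main}, and its hypothesis is checked in
\S\ref{verify}. Section \ref{ext} discusses extensions and what remains open.

\section{Background}\label{background}

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$. Constants may depend on the
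manifold, the observable and the fixed small parameters, but never on a point or a time.

\subsection{Geometry of the geodesic flow}
Throughout, $M$ is a closed connected $C^\infty$ manifold of non-positive curvature
and dimension at least two. A general reference is \cite{Ba}. The generator of the
flow is $X$, and $\gamma_v$ is the geodesic with initial vector $v$. On $v^\perp$ we
have the symmetric operator $Ke=-R(e,v)v$, and $K\ge0$. All Jacobi fields along
$\gamma_v$ are perpendicular to it. They solve $J''=KJ$, and $|J|$ is convex. For a
perpendicular field $J$, let
\[
\EEE(J)=\big(|J'|^2+\ip{KJ}{J}\big)^{1/2}.
\]
If $J$ is a Jacobi field, then $\ip{J}{J'}'=\EEE(J)^2$.

The set $\Sing$ consists of the vectors whose geodesic has a non-zero parallel
Jacobi field. We assume that $M$ has rank one, meaning that the complement $\Reg$ is
non-empty. The restriction of $m$ to $\Reg$ is ergodic \cite{Pe,BB,Bu}. In particular
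$\Reg$ is connected, since its components are open and invariant.

Let $\VVV$ be the bundle of orthonormal pairs $(v,e)$. Parallel transport along
$\gamma_v$ defines a flow $G_t$ on $\VVV$, whose generator we also call $X$. Set
\[
\kappa(v,e)=\ip{Ke}{e},\qquad I_r(v,e)=\int_{-r}^r\kappa(G_t(v,e))\,dt,\qquad
\lambda_r(v)=\min_eI_r(v,e).
\]
We also regard $I_r(v,\cdot)$ as a quadratic form on $v^\perp$. The function
$\lambda_r$ is Lipschitz, even in $v$ and non-decreasing in $r$, and
$\Reg=\bigcup_r\{\lambda_r>0\}$. Comparing a piecewise $C^1$ perpendicular field $J$
with the parallel field through $J(0)$ gives
\begin{equation}\label{index}
I_r(v,J(0))\lesssim\int_{-r}^r\EEE(J)^2\,dt.
\end{equation}

We use two standard facts from calculus. Since $\kappa\ge0$, Glaeser's inequality gives
\begin{equation}\label{glaeser}
|d\kappa|\lesssim\sqrt\kappa .
\end{equation}
If $u$ ranges over a bounded subset of $C^\infty[-1,1]$, then by interpolation, for
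all $j\geq 0$ and $\eta\in(0,1)$,
\begin{equation}\label{interp}
|u^{(j)}(0)|\lesssim\|u\|_{L^1}^{1-\eta}.
\end{equation}

\subsection{The escape condition}

\begin{hypothesis}\label{E}
There are $r,c,\alpha>0$ such that, for all $T>0$,
\[
m\Big\{v:\int_0^T\lambda_r(g_tv)^2\,dt\le c\Big\}\lesssim T^{-\alpha}.
\]
\end{hypothesis}

This hypothesis survives increasing $r$. It implies that $m(\Sing)=0$, so that $m$ is
ergodic. We write $\lambda=\lambda_r$, and for a small $\eps>0$ we define
\[
N(v,t)=\Big|\int_0^t\lambda(g_sv)^2\,ds\Big|,\qquad
\Lambda(v)=1+\int_\RR e^{-\eps N(v,t)}\,dt .
\]
Thus $N$ is a clock which stalls near $\Sing$, and $\Lambda$ measures the length of
the nearby stalls.

\begin{lemma}\label{moment}
Under Hypothesis \ref{E}, there is $p\in(0,1]$ such that $\int\Lambda^p\,dm<\infty$
for every $\eps>0$.
\end{lemma}

\begin{proof}
We may take $\alpha\le1$. If $N(v,T)\le jc$, then the clock advances by at most $c$ on
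some subinterval of $[0,T]$ of length $T/j$. For $s$ in the first half of this
subinterval, $N(g_sv,T/2j)\le c$. By invariance of $m$,
\[
m\{N(\cdot,T)\le jc\}\le2j\,m\{N(\cdot,T/2j)\le c\}\lesssim j^2T^{-\alpha}.
\]
So the first time $t_j>0$ at which $N=jc$ satisfies $\int t_j^p\,dm\lesssim j^2$, where
$p=\alpha/2$. Now use $\int_0^\infty e^{-\eps N}dt\le\sum_{j\ge0}e^{-\eps cj}t_{j+1}$.
Negative times are handled by the flip $v\mapsto-v$.
\end{proof}

Fix an upper bound $C_0$ for the principal curvatures of spheres of radius at least
$1$ in the universal cover.

\begin{lemma}\label{contract}
There is $\beta>0$ with the following property. If a Jacobi field along $\gamma_v$
satisfies $J'=UJ$ on $[s,t]$, with $U$ symmetric and $0\le U\le C_0$, then
\[
|J(s)|\lesssim|J(t)|\exp\Big(-\beta\int_s^t(\lambda+\lambda^2)(g_uv)\,du\Big).
\]
\end{lemma}

\begin{proof}
For $u\in[s+r,t-r]$, \eqref{index} and $\ip{J}{J'}\ge0$ give
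\[
\lambda(g_uv)|J(u)|^2\lesssim\ip{J}{J'}(u+r)\lesssim|J(u)|^2\,(\log|J|)'(u+r).
\]
Integrate in $u$, and use that $\lambda$ is bounded.
\end{proof}

Applied to horospheres, the lemma shows that $m$ is a hyperbolic measure under
Hypothesis \ref{E}. From now on, $\eps\le\beta/2$.

\subsection{Symbolic dynamics}\label{coding}
Assume Hypothesis \ref{E}, and let $\gamma$ be a regular closed geodesic. We use the
following results of Araujo, Lima and Poletti \cite{ALP} and Lima and Poletti
\cite{LP}; see also \cite{LMN}. Any two hyperbolic ergodic measures of a rank one
geodesic flow are homoclinically related. They therefore lift to one suspension flow
over an irreducible countable Markov shift, whose roof is H\"older and bounded away
from $0$ and $\infty$. The projection to $T^1M$ is H\"older, and is finite-to-one on
a set carrying every invariant probability measure. The geometric potential gives a
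bounded H\"older potential on the shift, up to a coboundary.

We apply this to $m$ and the measure on $\gamma$. By Pesin's formula and Ruelle's
inequality, an ergodic lift of $m$ comes from an equilibrium state of this H\"older
potential. By \cite{BS}, it has full support, and its one-sided first return map to
any symbol is Gibbs--Markov with full branches; see also \cite{LLS}. We induce on a
symbol visited by a periodic lift of $\gamma$. This yields the following structure.

\begin{enumerate}
\item The flow $(g_t,m)$ is a factor of a suspension flow over a two-sided countable
full shift $(\Delta,\Phi,P)$. The roof $\tau$ is integrable and bounded below by some
$\tau_0>0$. Some periodic orbit of the suspension projects to $\gamma$.
\item The transfer operator $\mathcal L$ of the one-sided factor has a spectral gap
on H\"older functions \cite{AD}.
\item If $f$ is H\"older, its integral from $(x,0)$ to $(x,\tau(x))$ equals
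$\varphi(x)+\chi(x)-\chi(\Phi x)$. Here $\chi$ is bounded and continuous, and
$\varphi\in L^1(P)$ depends only on future coordinates. The H\"older seminorms of
$\varphi$ on the $1$-cylinders are uniformly bounded. (Apply Sinai's lemma before
inducing.)
\end{enumerate}
We need no information on the tail of $\tau$.

\section{Construction of approximate unstable bundles}\label{construction}

\subsection{Spheres and transport equations}
We write a tangent vector to $T^1M$ orthogonal to $X$ as a pair $(y^h,y^v)$ of its
horizontal and vertical components in $v^\perp$. The Levi-Civita connection induces,
by orthogonal projection, a connection on the bundle with fibers $v^\perp$. We write
$\nabla^H_e$ and $\nabla^V_e$ for its derivatives along $(e,0)$ and $(0,e)$, and
$(e_i)$ for an orthonormal basis of $v^\perp$. If $e$ is parallel along the flow, then
\begin{equation}\label{comm}
[\nabla_X,\nabla^V_e]=-\nabla^H_e,\qquad
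[\nabla_X,\nabla^H_e]=-\nabla^V_{Ke}+\Omega(e),
\end{equation}
where $\Omega$ is a smooth tensor coming from the curvature of the connection.

For $t\ge0$, let $U=U_t(v)$ be the shape operator, at the footpoint of $v$, of the
sphere in the universal cover centered at $\gamma_v(-t-1)$. It is smooth in $(t,v)$,
and $(1+t)^{-1}\le U_t\le C_0$. We call a Jacobi field \emph{$t$-spherical} if it
vanishes at time $-t-1$. Such a field satisfies
$J'(-s)=U_{t-s}(g_{-s}v)J(-s)$ for $0\le s\le t$.

The operator $\nabla^U_e=\nabla^H_e+\nabla^V_{Ue}$ is covariant differentiation along
the sphere. Define
\[
A_t(e)=\nabla^U_eU_t,\qquad a_t=\sum_iA_t(e_i)e_i,\qquad
\omega_t=\sum_i(\nabla^V_{e_i}U_t)e_i .
\]
For a section $y$, put $\Div^Uy=\sum_i\ip{\nabla^U_{e_i}y}{e_i}$. The divergence of
$(y^h,y^v)$ with respect to $m$ is
$\sum_i\ip{\nabla^H_{e_i}y^h+\nabla^V_{e_i}y^v}{e_i}$. Hence
\begin{equation}\label{div}
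\Div(y,Uy)=\Div^Uy+\ip{\omega}{y},\qquad
\int\ip{\omega}{y}\,dm=-\int\Div^Uy\,dm .
\end{equation}

Let $D=\partial_t+\nabla_X$. The Riccati equation is $DU=K-U^2$. With \eqref{comm} it
gives $[D,\nabla^U_e]=-\nabla^U_{Ue}+\Omega(e)$, and so
\begin{equation}\label{ode}
\begin{aligned}
DU&=K-U^2,\\
DA(e)&=-A(Ue)-UA(e)-A(e)U+\nabla^U_eK+[\Omega(e),U],\\
D\omega&=-U\omega-a+\omega_K,\qquad\text{where }\omega_K=\textstyle\sum_i(\nabla^V_{e_i}K)e_i.
\end{aligned}
\end{equation}
For the last line, start from
\[
D\nabla^V_eU=\nabla^V_eK-(\nabla^V_eU)U-U\nabla^V_eU-A(e)+\nabla^V_{Ue}U .
\]
When we take $e=e_i$, apply this to $e_i$ and sum, the second and fifth terms cancel.

We view \eqref{ode} as a system of ordinary differential equations along an orbit. If
$x'=-Ux$ and $J'=UJ$, then $\ip{x}{J}$ is constant. So solutions of $x'=-Ux$ decay in
forward time at the rate given by Lemma \ref{contract}.

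\subsection{Basic estimates}
Let $\Xi$ be the vector field on $\VVV$ which transports $(v,e)$ in parallel along
the geodesic with initial vector $e$. The curvature term mentioned in the
introduction is
\[
q=\Xi^2\kappa .
\]
For $J\in v^\perp$ we write $q(J)=|J|^4q(v,J/|J|)$.

\begin{lemma}\label{taylor}
With maxima taken over the $t$-spherical fields with $|J(0)|=1$,
\begin{align*}
|A_t|&\lesssim1+\max_J\int_{-t}^0\EEE(J)|J|\,du,\\
\Div^Ua_t&\lesssim(1+|A_t|)^2+\max_J\int_{-t}^0\big(\EEE(J)|J|+|q(J)|\big)\,du .
\end{align*}
The second estimate is only an upper bound.
\end{lemma}

\begin{proof}
Let $b$ be the distance from $\gamma_v(-t-1)$. For $e\in v^\perp$, let $b_j(e)$ be the
coefficient of $s^j$ in the Taylor expansion of $b(\exp(se))$. Take $|e|=1$, and let
$J$ be the $t$-spherical field with $J(0)=e$. Let $L(s)$ be the length of the curve
$u\mapsto\exp(sJ(u))$, $-t-1\le u\le0$, and let $L_j$ be its Taylor coefficients.

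The function $L(s)-b(\exp(se))$ is non-negative. By the second variation formula,
$L''(0)=\ip{U_te}{e}$, so the $2$-jet of this function vanishes. It follows that
\begin{equation}\label{b34}
b_3(e)=L_3,\qquad b_4(e)\le L_4 .
\end{equation}

The speed of the curve at time $u$ is $|W(s)|$, where $W$ solves the Jacobi equation
along $s\mapsto\exp(sJ(u))$ with $W(0)=\gamma_v'(u)$ and $W'(0)=J'(u)$. The
coefficient of $s^j$ in $|W(s)|$ is a homogeneous polynomial of degree $j$ in
$(J,J')$ with bounded coefficients. The interval $[-t-1,-t]$ contributes $O(1)$ to
$L_j$. On $[-t,0]$ we have $|J'|\lesssim|J|\le1$, so for $j=3,4$ the monomials
involving $J'$ are $O(\EEE(J)|J|)$.

To find the remaining monomials, take $J'=0$ and $|J|=1$, and put $w=\gamma_v'(u)$.
In a parallel frame, $W''=B(s)W$, where $B\ge0$ and $\ip{B^{(j)}(0)w}{w}=\Xi^j\kappa$.
Since $|B(0)w|^2\lesssim\kappa$, we obtain
\[
|W(s)|=1+\frac{s^2}2\kappa+\frac{s^3}6\Xi\kappa+\frac{s^4}{24}\big(q+O(\kappa)\big)+O(s^5).
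\]
By \eqref{glaeser} and \eqref{b34},
\[
|b_3(e)|\lesssim1+\int_{-t}^0\EEE(J)|J|,\qquad
b_4(e)\lesssim1+\int_{-t}^0\big(\EEE(J)|J|+|q(J)|\big).
\]

In normal coordinates, the sphere is the graph of a function $-\phi$ over $v^\perp$.
The Hessian of $b$ annihilates $v$, and its derivative in the direction $v$ is
bounded by the Riccati equation. Hence the cubic and quartic parts of $\phi$ are
$b_3$ and $b_4+O(1)$. At the origin, the first two covariant derivatives of the second
fundamental form are $\partial^3\phi+O(1)$ and
$\partial^4\phi+O((1+|\partial^3\phi|)^2)$. This proves the first estimate, and shows
that $\Div^Ua_t$ differs by $O((1+|A_t|)^2)$ from
$\sum_{i,j}\partial_i^2\partial_j^2b_4$. The latter is a fixed positive multiple of
the mean of $b_4$ over the unit sphere.
\end{proof}

Let $\Lambda_t(v)=1+\int_0^te^{-\eps N(v,-s)}ds$, so that
$\Lambda_t\le\min\{\Lambda,1+t\}$. Let $J$ be $t$-spherical with $|J(0)|=1$. For
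$0<s\le t$ and $0<\eta\le1$, we have
\begin{equation}\label{decay}
|J(-s)|\lesssim(\Lambda_t/s)^\eta,\qquad\int_{-t-1}^{-s}\EEE(J)^2\,du\le1/s .
\end{equation}
The first bound follows from Lemma \ref{contract} and
$se^{-\eps N(v,-s)}\le\Lambda_t$. The integral in the second equals $|J|\,|J|'$ at time
$-s$, and $|J|$ is convex.

\begin{lemma}\label{pointwise}
For every $\eta\in(0,1]$,
\[
|A_t|\lesssim\Lambda_t^\eta,\qquad|\omega_t|\lesssim\Lambda_t^2,\qquad
U_t\gtrsim\Lambda_t^{-1}.
\]
Also $U_{t+r}(g_rv)\gtrsim\lambda(v)$ for $t\ge r$, and
$U_s(v)+U_t(-v)\gtrsim\lambda(v)$ for $s,t\ge0$.
\end{lemma}

\begin{proof}
By \eqref{decay} and Cauchy--Schwarz, the integral of $\EEE(J)|J|$ over
$[-2s,-s]\cap[-t,0]$ is $O((\Lambda_t/s)^\eta)$. Summing over dyadic $s$ gives
\begin{equation}\label{EJ}
\int_{-t}^0\EEE(J)|J|\,du\lesssim\Lambda_t^\eta ,
\end{equation}
and hence the bound on $A_t$. Since
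$\Lambda_{t-s}(g_{-s}v)\le e^{\eps N(v,-s)}\Lambda_t(v)$, solving the last equation in
\eqref{ode} gives
\[
|\omega_t|\lesssim1+\Lambda_t\int_0^te^{-(\beta-\eps)N(v,-s)}ds\lesssim\Lambda_t^2 .
\]
Next let $s=C\Lambda_t$ with $C$ large. If $s>t$, then $U_t\ge(1+s)^{-1}$. Otherwise
$|J(-s)|\le1/2$ by \eqref{decay}, and convexity gives $U_t\ge1/(2s)$.

The last two bounds follow from \eqref{index} and the identity
$\ip{U_tJ(0)}{J(0)}=\int_{-t-1}^0\EEE(J)^2$. For the final one, we join the spherical
fields at $v$ and $-v$ which have the same value at time $0$. This works if
$s,t\ge r$, and otherwise the sum is at least $(1+r)^{-1}$.
\end{proof}

\subsection{The curvature estimate}
The following estimate is local in time, and does not use Hypothesis \ref{E}. It says
that $q^2$ is, on average, almost bounded by the curvature itself.

\begin{proposition}\label{curv}
For $s\ge1$, let
\[
H_s(v)=\max_e\frac{|q(v,e)|}{(I_1(v,e)+s^{-2})^{1/2}} .
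\]
Then $\|H_s\|_{L^2(m)}\lesssim s^\eta$ for every $\eta>0$.
\end{proposition}

\begin{proof}
Call $(v,e)$ \emph{$(\delta,\ell)$-bad} if $I_1(v,e)\le\delta$ and $|q(v,e)|\ge\ell$.
Let $B(\delta,\ell)\subset T^1M$ be the projection of the set of bad pairs. We claim
that for all small $\eta>0$ and all $\delta\lesssim1$,
\begin{equation}\label{bad}
m(B(\delta,\ell))\lesssim\delta^{1-C\eta}\ell^{-2},
\end{equation}
where $C$ depends only on the dimension. This suffices, because
\[
H_s^2\lesssim1+\sum\ell^2\delta^{-1}\mathbf 1_{B(\delta,\ell)},
\]
where the sum is over the $O(\log^22s)$ dyadic pairs with
$s^{-2}\le\delta\lesssim1$ and $\sqrt\delta\le\ell\lesssim1$.

Put $\rho=\delta^{1/2-\eta}$. In proving \eqref{bad}, we may assume that $\delta$ is
small and $\ell/\rho$ is large. We study the functions
\[
\kappa_1=\Xi\kappa,\qquad\kappa_2=X\Xi\kappa .
\]

\emph{Step 1. At a bad pair, $\kappa_1$, $\kappa_2$ and their derivatives along the
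fiber of $\VVV\to T^1M$ are $O(\rho)$.}
Write $R(a,b,c,d)=\ip{R(a,b)c}{d}$, so that $\kappa_1=-(\nabla_eR)(e,v,v,e)$. Let $z$
be a unit vector orthogonal to $v$ and $e$, and let $\partial_z$ be the derivative as
$e$ turns towards $z$. The second Bianchi identity gives
\begin{align*}
\partial_z\kappa_1&=-(\nabla_zR)(e,v,v,e)-2(\nabla_eR)(z,v,v,e)\\
&=-3(\nabla_zR)(e,v,v,e)+2(\nabla_vR)(e,z,v,e).
\end{align*}
Transport $v,e,z$ in parallel along $\gamma_v$, and consider the functions of time
\[
u_0=\kappa_1,\qquad u_1=(\nabla_zR)(e,v,v,e),\qquad u_2=R(e,z,v,e).
\]
Each is a constant multiple of a first derivative of $\kappa$ on $\VVV$; for $u_2$,
turn $v$ towards $z$. By \eqref{glaeser}, each is $O(\sqrt\delta)$ in $L^1[-1,1]$. By
\eqref{interp}, their values and derivatives at time $0$ are $O(\rho)$. This completes
the step, since
\[
\kappa_2=u_0',\qquad\partial_z\kappa_1=-3u_1+2u_2',\qquad
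\partial_z\kappa_2=-3u_1'+2u_2'' .
\]

\emph{Step 2. The two functions are independent.}
Let $\Theta$ be the vector field on $\VVV$ which rotates $(v,e)$ in its own plane,
turning $v$ towards $e$. The plane does not change, so $\Theta\kappa_1=-X\kappa$ and
$\Theta\kappa_2=q-X^2\kappa$. Thus
\[
\mathcal J:=(d\kappa_1\wedge d\kappa_2)(\Xi,\Theta)=q(q-X^2\kappa)+X\kappa\cdot\Xi\kappa_2 .
\]
At a bad pair, \eqref{interp} gives $|X\kappa|+|X^2\kappa|\lesssim\rho^2$, and hence
$\mathcal J\ge\ell^2/2$. Note that $\Xi$ and $\Theta$ are the lifts of $(e,0)$ and
$(0,e)$ given by our connection.

\emph{Step 3. The volume bound.}
Cover $\VVV$ by $O(\delta^{-C\eta})$ coordinate boxes of side $\delta^\eta$. We use
coordinates $(x,\zeta)$, where $x$ is a coordinate on $T^1M$. On each box, approximate
$\kappa_i$ and $\mathcal J$ to within $\delta^2$ in $C^1$ by Taylor polynomials
$\tilde\kappa_i$ and $\tilde{\mathcal J}$, whose degree depends only on $\eta$. The bad
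pairs in the box lie in the semialgebraic set
\[
\big\{|\tilde\kappa_i|\le C'\rho,\ |\partial_\zeta\tilde\kappa_i|\le C'\rho\ (i=1,2),\
\tilde{\mathcal J}\ge\ell^2/3\big\}.
\]
Let $\tilde B$ be its projection to the $x$ coordinates. Over $\tilde B$, the set has
a semialgebraic section $\zeta(x)$ of bounded complexity, which is $C^1$ off a null
set \cite{BCR}.

Let $\vartheta_i$ be the $1$-form on $\tilde B$ obtained by evaluating $d\kappa_i$, at
$(x,\zeta(x))$, on the lifts given by the connection. Then
$|\vartheta_1\wedge\vartheta_2|\gtrsim\mathcal J\gtrsim\ell^2$. Since the fiber
derivatives are $O(\rho)$, the chain rule gives
\[
\vartheta_i=d\big(\tilde\kappa_i(x,\zeta(x))\big)+\sum_jO(\rho)\,d\zeta_j+\sum_jO(\rho)\,dx_j .
\]
Therefore $\ell^2\lesssim\sum|du\wedge dw|$ almost everywhere on $\tilde B$, where $u$
and $w$ range over the functions $\tilde\kappa_i(x,\zeta(x))$, $\rho\zeta_j(x)$ and
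$\rho x_j$. These functions are $O(\rho)$, and are semialgebraic of bounded
complexity. So on each plane parallel to a coordinate $2$-plane, every value of
$(u,w)$ has a bounded number of non-degenerate preimages. The area formula and Fubini
give $\int_{\tilde B}|du\wedge dw|\,dx\lesssim\rho^2$. Hence
$m(\tilde B)\lesssim\rho^2\ell^{-2}$, and summing over the boxes proves \eqref{bad}.
\end{proof}

\subsection{Integrability of the distortion}

\begin{proposition}\label{fisher}
Assume Hypothesis \ref{E}, and let $\CCC$ be a compact set on which $\lambda>0$. Then
there is $p_*>2$ such that
\[
\sup_{T\ge1}\frac1T\int_0^T\!\!\int_\CCC|\omega_t|^{p_*}\,dm\,dt<\infty .
\]
\end{proposition}

\begin{proof}
Let $0<\eta\le p/4$ be small, and put
$\mathcal I(t)=\int\Lambda_t^\eta|\omega_t|^2dm$. We need two properties of the
weight. First, $D\Lambda_t=1-\eps\lambda^2(\Lambda_t-1)\le1$. Second,
$|d(\lambda^2)|\lesssim\lambda$ almost everywhere, so Lemma \ref{contract} gives
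\begin{equation}\label{dN}
|\nabla^UN(\cdot,-s)|\lesssim
\int_0^s\lambda(g_{-u}v)\exp\Big(-\beta\int_0^u\lambda(g_{-u'}v)\,du'\Big)du\lesssim1
\end{equation}
for $s\le t$. Hence $|\nabla^U\Lambda_t|\lesssim\Lambda_t$. This is the reason for using
$\lambda^2$ in the clock.

By invariance of $m$ and \eqref{ode},
\[
\mathcal I'(t)\le\int\Lambda_t^\eta\Big(\frac{\eta|\omega|^2}{\Lambda_t}-2\ip{U\omega}{\omega}\Big)dm
+2\int\ip{\omega}{\Lambda_t^\eta(\omega_K-a)}\,dm .
\]
Take $\eta$ so small that $U_t\ge\eta/\Lambda_t$, and apply \eqref{div} to the last
integral. The term $\Div^Ua$ appears with a positive sign, so the upper bound of Lemma
\ref{taylor} applies. Together with \eqref{EJ}, it gives
\begin{equation}\label{energy}
\mathcal I'(t)+\int\Lambda_t^\eta\ip{U\omega}{\omega}\,dm\lesssim
\int\Big(\Lambda^{3\eta}+\Lambda^\eta\max_J\int_{-t}^0|q(J)|\,du\Big)dm .
\end{equation}

Let $s\ge2$. Since $|J|\le1$, at each time in $[-t,0]$ we have
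\[
|q(J)|\le|J|\,H_s\,\big(I_1(\cdot,J)+s^{-2}\big)^{1/2}.
\]
By \eqref{index} and \eqref{decay}, the integral of $I_1(\cdot,J)+s^{-2}$ over
$[-2s,-s]\cap[-t,0]$ is $O(1/s)$. Cauchy--Schwarz now gives
\[
\max_J\int_{-t}^0|q(J)|\,du\lesssim1+\sum_{s=2,4,8,\dots}\Big(\frac\Lambda s\Big)^\eta
\Big(\frac1s\int_s^{2s}H_s(g_{-u}v)^2\,du\Big)^{1/2}.
\]
So the right side of \eqref{energy} is bounded by a constant times
\[
\int\Lambda^{3\eta}\,dm+\|\Lambda^{2\eta}\|_2\sum_{s=2,4,8,\dots}s^{-\eta}\|H_s\|_2 .
\]
This is finite by Lemma \ref{moment} and Proposition \ref{curv}. Integrating
\eqref{energy} and using $|\omega_t|\lesssim\Lambda_t^2$, we obtain for $T\geq1$
\[
\int_0^T\!\!\int|\omega_t|^{\eta/2}\ip{U_t\omega_t}{\omega_t}\,dm\,dt\lesssim T .
\]

For $v\in\CCC$ and $t\ge r$, Lemma \ref{pointwise} gives $U_{t+r}(g_rv)\gtrsim1$.
Solving \eqref{ode} backwards for the bounded time $r$ gives
$|\omega_t(v)|\lesssim|\omega_{t+r}(g_rv)|+\Lambda(v)^\eta$. For $t\le r$, $\omega_t$ is
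bounded. The proposition follows with $p_*=2+\eta/2$.
\end{proof}

\section{Main Theorem}\label{s.main}

\begin{theorem}\label{main}
Let $M$ be a closed $C^\infty$ rank one manifold of non-positive curvature which
satisfies Hypothesis \ref{E}. Let $f$ be a H\"older continuous function with compact
support in $\Reg$ and $\int f\,dm=0$. Then
\begin{equation}\label{var}
\int F(\cdot,T)^2\,dm\lesssim T\qquad(T\ge1),
\end{equation}
and $F(\cdot,T)/\sqrt T$ converges in distribution to $\mathcal N(0,\sigma^2)$ for some
$\sigma\ge0$. We have $\sigma=0$ if and only if $f$ has zero integral around every
closed geodesic.
\end{theorem}

We prove \eqref{var} first, and then deduce the other statements from it.

\subsection{Splitting the observable}
Let $\theta\in(0,1)$ be a H\"older exponent of $f$. There is a $C^{1,\theta}$ vector
field $Y$ with compact support in $\Reg$ such that $\Div Y=f$. Indeed, by Schauder
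theory the gradient of a solution to Poisson's equation with source $f$ is
$C^{1,\theta}$, and it is smooth off the support of $f$. Multiply it by a cutoff which
is compactly supported in $\Reg$ and equals $1$ near the support of $f$. The error in
the divergence is smooth, has mean zero, and has compact support in $\Reg$. Since
$\Reg$ is connected, this error is the divergence of a smooth field with compact
support in $\Reg$.

Choose a compact set $\CCC=-\CCC\subset\Reg$ whose interior contains the support of
$Y$, and increase $r$ so that $\lambda>0$ on $\CCC$. Write $Y=(y^h,y^v)+y^0X$.

For $s,t\ge0$, put $U=U_s(v)$, $S=-U_t(-v)$ and $Q=U-S$. By Lemma \ref{pointwise},
$Q\gtrsim1$ on $\CCC$. With $y=Q^{-1}(y^v-Sy^h)$ and $\bar y=y^h-y$, we have
\begin{equation}\label{split}
f=\Div(y,Uy)+\Div(\bar y,S\bar y)+Xy^0 .
\end{equation}
Denote the first term by $h_{s,t}(Y)$. Let $\bar A$ and $\bar\omega$ be defined from $S$
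in the way that $A$ and $\omega$ are defined from $U$. Up to sign, they equal $A_t(-v)$
and $\omega_t(-v)$. Differentiating $Uy+S\bar y=y^v$ gives
\[
Q\nabla y=\nabla y^v-S\nabla y^h-(\nabla U)y-(\nabla S)\bar y .
\]
Moreover $\nabla^U_eS=\bar A(e)+\nabla^V_{Qe}S$. When we substitute in \eqref{div}, the
factor $Q$ in the last term cancels $Q^{-1}$, and we obtain
\begin{equation}\label{formula}
\begin{aligned}
h_{s,t}(Y)={}&\sum_i\ip{\nabla^U_{e_i}y^v-S\nabla^U_{e_i}y^h-A(e_i)y-\bar A(e_i)\bar y}{Q^{-1}e_i}\\
&+\ip{\omega}{y}-\ip{\bar\omega}{\bar y}.
\end{aligned}
\end{equation}
This expression is linear in the $1$-jet of $Y$ and affine in
$(A,\omega,\bar A,\bar\omega)$. Its coefficients are smooth functions of $(v,U,S)$,
which ranges over a compact set on which $Q$ is invertible.

Fix $T\ge1$. By Proposition \ref{fisher}, there is $T'\ge T+e^{T+1}$ for which
$\int_\CCC|\omega_{T'}|^{p_*}dm\lesssim1$. Take $s=t=T'$, and write $Z=(y,Uy)$ and
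$h=\Div Z$. By \eqref{formula} and Lemmas \ref{moment} and \ref{pointwise},
\begin{equation}\label{hp}
\|h\|_{p_*}\lesssim1 .
\end{equation}
The last term of \eqref{split} has bounded time integrals. The flip turns the second
term into one of the same form as the first. So \eqref{var} will follow from the
corresponding bound for $h$, with a constant independent of $T$.

\subsection{The variance bound}
We first approximate $h$ by functions which see only $k+1$ units of the clock in each
direction.

\begin{lemma}\label{approx}
There are $c_1>0$ and Lipschitz functions $h_k$ supported in $\CCC$, for
$1\le k\le\lceil T\rceil$, such that $\|h-h_k\|_2\lesssim e^{-c_1k}$. For almost every
$v$ and every Jacobi field $J$ along $\gamma_v$, they satisfy
\begin{equation}\label{dh}
|dh_k(J(0),J'(0))|\lesssim e^{2k}\sup\big\{|J(u)|+|J'(u)|:|u|\le e^k,\ N(v,u)\le k+1\big\}.
\end{equation}
\end{lemma}

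\begin{proof}
Put $\nu=\min\{\beta,\theta\}/6$, $\delta=p\nu/8$ and $T_k=e^{\delta k}$, and define
$\Lambda$ using $\eps=\delta/4$. Mollify $Y$ to obtain $Y_k$, supported in $\CCC$, with
$\|Y-Y_k\|_{C^1}\lesssim e^{-\theta k}$ and $\|Y_k\|_{C^2}\lesssim e^k$. Let $\psi\ge0$
be smooth, supported in $[0,1]$, and of integral $1$. Define
\begin{gather*}
w_k(v,s)=\lambda(g_{-s}v)^2\,\psi(N(v,-s)-k),\\
h_k(v)=\int_0^{T_k}\!\!\int_0^{T_k}h_{s,t}(Y_k)(v)\,w_k(v,s)\,w_k(-v,t)\,ds\,dt .
\end{gather*}
The total weight is at most $1$. It equals $1$ if $\Lambda(v)<e^{\delta k/2}$, because
then $N(v,\pm T_k)\ge k+1$.

Suppose that $\Lambda(v)\le e^{\nu k}$, $s\le T_k$ and $w_k(v,s)\ne0$. The triples
$(U,A,\omega)$ with indices $T'$ and $s$ are the values at time $0$ of two solutions of
\eqref{ode} on $[-s,0]$. By Lemma \ref{pointwise}, both solutions are $O(e^{3\nu k})$ on
this interval. Let $n(u)$ be the advance of the clock from time $-s$ to time $u$.

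The difference of the two Riccati solutions satisfies
\[
(U-\tilde U)'=-U(U-\tilde U)-(U-\tilde U)\tilde U,
\]
so it is $O(e^{-\beta n})$. The difference of the two values of $A$ satisfies the
homogeneous part of its equation in \eqref{ode}, with a source of size
$O(e^{3\nu k-\beta n})$. As $s\le e^{\nu k}$, variation of constants shows that it is
$O(e^{4\nu k-\beta n})$. In the same way, the difference of the two values of $\omega$
is $O(e^{5\nu k-\beta n})$. At time $0$ we have $n\ge k$. The same applies at $-v$, so
for every $(s,t)$ of non-zero weight, \eqref{formula} gives
\[
|h_{s,t}(Y_k)(v)-h(v)|\lesssim e^{(5\nu-\beta)k}+e^{(3\nu-\theta)k}\lesssim e^{-\nu k}.
\]
Since $\Lambda_s\le1+s$, we also have $|h_k|\lesssim T_k^2$ everywhere. Therefore
\[
\|h-h_k\|_2\lesssim e^{-\nu k}+\big\|h\mathbf 1_{\{\Lambda\ge e^{\delta k/2}\}}\big\|_2
+T_k^2\,m\{\Lambda>e^{\nu k}\}^{1/2}.
\]
The second term is exponentially small by \eqref{hp}, H\"older's inequality and Lemma
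\ref{moment}. The third is $O(e^{-p\nu k/4})$.

For \eqref{dh}, differentiate \eqref{ode} along $(J,J')$. The resulting system is
triangular, with contracting homogeneous parts. For $s\le T_k$ we have
$|A_s|\lesssim T_k$ and $|\omega_s|\lesssim T_k^2$. So the derivatives of $U_s$, $A_s$
and $\omega_s$ are respectively $O(T_k)$, $O(T_k^3)$ and $O(T_k^4)$ times
$\sup_{[-s,0]}(|J|+|J'|)$. The derivative of $w_k(\cdot,s)$ is $O(T_k)$ times the same
supremum, and vanishes if $N(v,-s)>k+1$. Thus \eqref{dh} holds with the factor
$e^kT_k^6\le e^{2k}$.
\end{proof}

\begin{proof}[Proof of \eqref{var}]
We have $\mathbf 1_\CCC\lesssim\lambda^2$. So an orbit spends time $O(k)$ in $\CCC$ while
the clock advances by $k$. By Cauchy--Schwarz and invariance of $m$, if $u_1$ and $u_2$
are supported in $\CCC$, then
\begin{equation}\label{schur}
\iint_{t\ge0,\ N(v,t)\le k}|u_1(v)\,u_2(g_tv)|\,dt\,dm\lesssim k\|u_1\|_2\|u_2\|_2 .
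\end{equation}
The second moment of $\int_0^Th\circ g_t\,dt$ is
$2\int_0^T\int_0^{T_1}\int h\cdot h\circ g_t\,dm\,dt\,dT_1$. It is therefore enough to
prove that
\begin{equation}\label{corr}
\Big|\int_0^{T_1}\!\!\int h\cdot h\circ g_t\,dm\,dt\Big|\lesssim1\qquad(0\le T_1\le T).
\end{equation}
Put $h_0=0$ and $d_k=h_k-h_{k-1}$, and write the first factor as
\[
h=\big(h-h_{\lceil T\rceil}\big)+\sum_{k=1}^{\lceil T\rceil}d_k .
\]
By \eqref{schur}, the first summand contributes $O(Te^{-c_1T})$.

Fix a constant $B\ge3$ with $\beta B\ge3+\beta$. Let $\xi\colon\RR\to[0,1]$ be smooth,
equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For given $k$, put
$\xi_t(v)=\xi(N(v,t)-Bk)$. By \eqref{schur}, the contribution of $(1-\xi_t)d_k$ to
\eqref{corr} is $O(ke^{-c_1k})$.

For the rest, let $Z_t$ be the pullback of $Z$ by $g_t$. Then $h\circ g_t=\Div Z_t$, so
\begin{equation}\label{parts}
\int\xi_td_k\cdot h\circ g_t\,dm=-\int d_k\,Z_t\xi_t\,dm-\int\xi_t\,Z_td_k\,dm .
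\end{equation}
The Jacobi field determined by $Z_t(v)$ is the $T'$-spherical field at $g_tv$ with value
$y(g_tv)$. By Lemma \ref{contract}, for $t-T'\le u\le t$,
\[
|J(u)|+|J'(u)|\lesssim\mathbf 1_\CCC(g_tv)\exp\Big(-\beta\int_u^t(\lambda+\lambda^2)\Big).
\]
As in \eqref{dN}, this gives $|Z_t\xi_t|\lesssim\mathbf 1_\CCC\circ g_t$. Also
$Z_t\xi_t=0$ where $N(\cdot,t)>Bk+1$. By \eqref{schur}, the first term on the right of
\eqref{parts} contributes $O(ke^{-c_1k})$.

Where $\xi_t\ne0$, the times which appear in \eqref{dh} lie in $[t-T',t]$, by the choice
of $T'$ and $B$. There,
\[
|Z_td_k|(v)\lesssim e^{(2+\beta)k}\,e^{-\beta N(v,t)}\,\lambda(g_tv)^2 .
\]
The integral of this over the times with $N(v,t)\ge Bk$ is
$O(e^{(2+\beta-\beta B)k})=O(e^{-k})$. Summing over $k$ proves \eqref{corr}.
\end{proof}

\subsection{From the variance bound to the CLT}
We use the notation of \S\ref{coding}, and write
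$\varphi_n=\sum_{j<n}\varphi\circ\Phi^j$. Note that $\int\varphi\,dP=0$. The next lemma
adapts an idea of \cite{Go}.

\begin{lemma}\label{L2}
The bound \eqref{var} implies that $\varphi\in L^2(P)$.
\end{lemma}

\begin{proof}
Let $\mathcal L_tu=\mathcal L(e^{it\varphi}u)$. By property (3) in \S\ref{coding},
$\|\mathcal L_t-\mathcal L\|=O(|t|)$ on H\"older functions. For small $t$, the operator
$\mathcal L_t$ has a leading eigenfunction $u_t=1+O(|t|)$ of integral $1$. Its
eigenvalue is
\[
z_t=\int e^{it\varphi}dP+\int(e^{it\varphi}-1)(u_t-1)\,dP=\int e^{it\varphi}dP+O(t^2).
\]
Suppose that $\varphi\notin L^2$. By Fatou's lemma, as $t\to0$,
\[
\frac{1-|\int e^{it\varphi}dP|^2}{t^2}
=\iint\frac{1-\cos t(\varphi(x)-\varphi(x'))}{t^2}\,dP\,dP\longrightarrow\infty .
\]
Thus $(1-|z_t|)/t^2\to\infty$, and the characteristic function of $\varphi_n/\sqrt n$
tends to $0$ at each non-zero point. By Esseen's concentration inequality,
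\begin{equation}\label{spread}
P(|\varphi_n|\le L\sqrt n)\to0\quad\text{for every }L .
\end{equation}

Let $\hat m$ be the measure on the suspension, and let $E=\Delta\times[0,\tau_0)$. Let
$E_t$ be the set of points of $E$ which are in $E$ at time $t$ and have
$|F(\cdot,t)|\le L\sqrt T$. If $L$ is large, then the ergodic theorem, \eqref{var} and
Chebyshev's inequality give $\int_0^T\hat m(E_t)\,dt\gtrsim T$ for large $T$.

On $E_t$ we have $F(\cdot,t)=\varphi_n+O(1)$, where $n\le T/\tau_0+1$ is the number of
returns to the base. For a given point, each $n$ accounts for a set of times of length
at most $\tau_0$. So by \eqref{spread},
\[
\int_0^T\hat m(E_t)\,dt\lesssim\sum_{n\le T/\tau_0+1}P(|\varphi_n|\le2L\sqrt T)=o(T),
\]
which is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
We follow Gordin \cite{Gor}. The function $\chi_1=\sum_{j\ge1}\mathcal L^j\varphi$ is
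bounded and H\"older. The function $\varphi_*=\varphi+\chi_1-\chi_1\circ\Phi$ lies in
$L^2$ by Lemma \ref{L2}, and $\mathcal L\varphi_*=0$. The invariance principle for
stationary reverse martingale differences shows that $\varphi_n$ satisfies the
functional CLT with variance $\int\varphi_*^2\,dP$. By \cite{Z}, this remains true for
the probability measure proportional to $\tau\,dP$.

Let $n(T)$ be the number of returns of a point $(x,u)$ of the suspension by time $T$.
Then $n(T)/T\to1/\int\tau\,dP$ almost surely, and
\[
|F(\cdot,T)-\varphi_{n(T)}(x)|\lesssim1+\tau(x)+\tau(\Phi^{n(T)}x).
\]
By invariance of $\hat m$, the law of each term on the right does not depend on $T$. The
CLT follows, with $\sigma^2=\int\varphi_*^2\,dP/\int\tau\,dP$.

If $\sigma=0$, then $\varphi_*=0$ almost everywhere, and hence everywhere by continuity
and full support. So $\varphi$ has zero sum over each periodic orbit, and
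$\int_\gamma f=0$. The regular closed geodesic $\gamma$ was arbitrary, and $f$ vanishes
on the singular ones. Conversely, suppose that all closed geodesic integrals of $f$
vanish. Then $\varphi$ is a coboundary, by the Liv\v sic theorem for countable shifts
\cite{Sa}. So the sequence $(\varphi_n)$ is tight, and $\sigma=0$.
\end{proof}

\section{Verifying the escape condition}\label{verify}

Because the exponent in Hypothesis \ref{E} may be arbitrarily small, the hypothesis can
often be checked without any dynamics. Let $\mathcal D_r(v)$ be the determinant of the
quadratic form $I_r(v,\cdot)$. A determinant of curvature operators is also the basis of
the proof of ergodicity in \cite{LL}.

\begin{theorem}\label{criteria}
Each of the following conditions implies Hypothesis \ref{E}.
\begin{enumerate}
\item For some $r$, the smooth function $\mathcal D_r$ has no zero of infinite order.
\item The metric is real-analytic.
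\item For some compact set $\CCC_0\subset\Reg$ and some $\alpha>0$, the set of $v$ whose
orbit avoids $\CCC_0$ during $[0,T]$ has measure $O(T^{-\alpha})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). Near each point, some iterated derivative of $\mathcal D_r$ in some fixed
direction is bounded away from zero. The one-dimensional sublevel set estimate and
compactness give $m\{\mathcal D_r\le\delta\}\lesssim\delta^{2\alpha}$ for some
$\alpha>0$. The eigenvalues of $I_r(v,\cdot)$ are bounded, so
$\mathcal D_r\lesssim\lambda_r$. If $N(v,T)\le1$, then $\lambda_r(g_tv)^2\le2/T$ for at
least half of the times in $[0,T]$. By invariance,
\[
m\{N(\cdot,T)\le1\}\le2m\big\{\lambda_r\le\sqrt{2/T}\big\}\lesssim T^{-\alpha}.
\]

Under (2), the function $\mathcal D_r$ is analytic on the connected manifold $T^1M$. For
large $r$, it is positive at a given regular vector. So (1) holds.

Under (3), choose $r$ so that $\lambda_r>0$ on $\bigcup_{0\le t\le1}g_t\CCC_0$. An orbit
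which meets $\CCC_0$ during $[0,T-1]$ then has $N(v,T)$ bounded below by a positive
constant.
\end{proof}

Theorem \ref{A} follows from Theorem \ref{main} and Theorem \ref{criteria}(2).

\section{Extensions and limits of the main result}\label{ext}

\subsection{Other initial distributions and several observables}
Since $m$ is ergodic, the CLT in Theorem \ref{main} also holds when $v$ is distributed
according to any probability measure which is absolutely continuous with respect to $m$
\cite{Z}. Our observables form a vector space, so the Cram\'er--Wold device gives joint
Gaussian limits for finitely many of them.

\subsection{Observables which do not vanish near the singular set}
The deduction of the CLT from \eqref{var} did not use the support of $f$. So under
Hypothesis \ref{E}, every mean zero H\"older observable which satisfies \eqref{var} obeys
the CLT. The surfaces of \cite{LMM2} have polynomial escape from their flat cylinder,
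and \eqref{var} fails on them for some H\"older observables. Whether \eqref{var} holds
for all mean zero H\"older observables when the metric is analytic is not settled here.

\subsection{Smooth metrics and other equilibrium states}
We have not shown that Hypothesis \ref{E} holds for every $C^\infty$ rank one metric.
It is the only input that our proof needs beyond smoothness, non-positive curvature and
rank one. Our argument integrates by parts against a smooth invariant volume, so it does
not address equilibrium states which are singular with respect to $m$.

\end{document}
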